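\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{\|#1\|_{\mathbb{T}}}

\begin{document}

\title[Uniform Fourier recovery in sublinear time]{Uniform signal recovery from Fourier measurements in sublinear time via regularized pursuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give deterministic greedy algorithms that recover every approximately $k$-sparse vector $v\in\C^N$ from one fixed set of Fourier measurements, with a running time that depends on $N$ only through $\log N$. For the discrete Fourier transform, earlier algorithms of this kind need at least order $k^2$ measurements.

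Our first algorithm needs $k\log^{O(1)}N$ measurements, which is optimal up to the logarithmic factor, and $k^2\log^{O(1)}N$ operations. It works on every finite abelian group, satisfies the $\ell_2/\ell_1$ error bound of convex programming, and is stable under arbitrary measurement errors.

Our second algorithm breaks the quadratic barrier in the running time as well. For every length $N$ and every fixed $\gamma>0$, it is an explicit deterministic sparse Fourier transform with an $\ell_1/\ell_1$ error bound that takes $k^{1+\gamma}\log^{O(1)}N$ operations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniform recovery from Fourier measurements}

Let $G=\Z_{q_1}\times\dots\times\Z_{q_d}$ be a finite abelian group of order $N\ge2$, with characters $\chi_\xi(h)=\exp(2\pi i\sum_l\xi_lh_l/q_l)$. A signal $v\in\C^G$ determines the function
$$
f=\sum_{\xi\in G}v(\xi)\chi_\xi .
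$$
The values of $f$ on a list $\Omega$ of $m$ points are the \emph{Fourier measurements} of $v$. We denote them by $\Phi v$, so the entries of the $m\times N$ matrix $\Phi$ have modulus one. We write $v_k$ for the vector that retains $k$ largest coordinates of $v$. The task is to approximate $v$ from $x=\Phi v+e$, where $e$ is an unknown error, about as well as $v_k$ does.

Cand\`es and Tao \cite{CT} showed that for $m=k\log^{O(1)}N$ random points, the matrix $\Phi/\sqrt m$ is a restricted isometry. The logarithmic factor was reduced in a line of work that includes \cite{RV,HR,BDJR,BIK}. As a consequence, $\ell_1$ minimization produces $\hat v$ with
\begin{equation}\label{CRT}
\|v-\hat v\|_2\le C\Big(\frac{\|v-v_k\|_1}{\sqrt k}+\frac{\|e\|_2}{\sqrt m}\Big),
\end{equation}
see \cite{CRT}. This guarantee is \emph{uniform}: once $\Omega$ is fixed, it holds for all $v$ and $e$.

Needell and Vershynin \cite{NV} proved that a greedy method, Regularized Orthogonal Matching Pursuit (ROMP), achieves \eqref{CRT} up to a factor $\sqrt{\log k}$. Later methods removed this factor \cite{NT,BD}. All of them examine the $N$ correlations of a residual with the columns of $\Phi$, so they take time at least $N$. For functions of many variables this is exponential in the dimension $d$.

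\subsection{Recovery in sublinear time}

Sparse Fourier transforms avoid this cost. They go back to Goldreich and Levin \cite{GL} and Kushilevitz and Mansour \cite{KM}; see also \cite{GGIMS,AGS}. In dimension one their running time is $k\log^{O(1)}N$, see \cite{HIKP}. Recently Cheraghchi and Lyu \cite{CL} gave a nonadaptive algorithm in every dimension with $O(k\log k\log N)$ measurements and running time polynomial in $k\log N$. These are guarantees for one signal, fixed before the random points are drawn.

Uniform guarantees in sublinear time have been much more expensive. Prony's method needs only $2k$ measurements, but it is unstable. The stable algorithms of Iwen \cite{I10,I13}, Akavia \cite{A}, Merhi, Zhang, Iwen and Christlieb \cite{MZIC}, and Li and Nakos \cite{LN} all use at least order $k^2$ measurements and operations.

Two earlier results come closest to ours. Gilbert, Strauss, Tropp and Vershynin \cite{GSTV} obtained the uniform error $\|v-v_k\|_1/\sqrt k$ with $k\log^{O(1)}N$ measurements and $k^2\log^{O(1)}N$ operations. Their matrix is designed for the purpose and is not a Fourier matrix. For the particular group $\Z_2^d$, Cheraghchi and Indyk \cite{CI} obtained a uniform $\ell_1/\ell_1$ bound in time $k^{1+\gamma}\log^{O(1)}N$, using condensers that are linear over $\Z_2$.

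This leaves the following problem, which to our knowledge has been open even for $G=\Z_N$. \emph{Is stable uniform recovery in sublinear time possible from substantially fewer than $k^2$ Fourier measurements, and ideally from $k\log^{O(1)}N$?}

\subsection{Uniform recovery in sublinear time}

We show that it is. Throughout, an arithmetic operation on complex numbers or on $O(\log N)$-bit integers, a comparison, and the evaluation of an elementary function each take unit time. Both of our algorithms have the following form.

\bigskip
\noindent\textsc{Regularized pursuit (outline)}

\nopagebreak\smallskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textsc{Input:} Measurements $x$ and a sparsity level $s$

\textsc{Output:} An approximation $g$ with at most $s$ frequencies

\begin{description}
\item[Initialize] Set $g=0$, and iterate the next three steps.
\item[Identify] Subtract the measurements of $g$ from $x$. Find a short list $T$ of frequencies that carries the significant part of the residual.
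\item[Estimate] Compute an estimate $u$ of the residual on $T$.
\item[Update] Replace $g$ by the $s$ largest components of $g+u$.
\end{description}
}}
\bigskip

\begin{theorem}[Nearly optimal number of measurements]\label{T:main}
For every finite abelian group $G$ of order $N$ and every $1\le k\le N$, there are a list $\Omega$ of $k\log^{O(1)}N$ points and a deterministic algorithm with the following property. For all $v$, all $e$ and all $\e\in(0,1/2)$, given $x=\Phi v+e$, the algorithm produces a $2k$-sparse vector $\hat v$ with
\begin{equation}\label{main bound}
\|v-\hat v\|_2\le\frac{4}{\sqrt k}\big(\|v-v_k\|_1+\|e\|_2\big)+\e\|v\|_2
\end{equation}
in time $k^2\log^{O(1)}N\cdot\log(1/\e)$. A randomized procedure finds such a list in time $k\log^{O(1)}N$ with probability at least $1-1/N$. All implied constants are absolute.
\end{theorem}

On cyclic groups, a few more measurements and a weaker norm allow an almost linear running time, with no randomness at all.

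\begin{theorem}[Almost linear time]\label{T:fast}
Fix $\gamma,c>0$. Given $1\le k\le N$, a deterministic algorithm computes a list $\Omega$ in $\Z_N$, and then from the measurements $\Phi v$ of any $v\in\C^N$ it computes a $k$-sparse vector $\hat v$ with
$$
\|v-\hat v\|_1\le4\|v-v_k\|_1+N^{-c}\|v\|_1 .
$$
The length of $\Omega$ and the total running time are at most $Ck^{1+\gamma}\log^C(2N)$, where $C$ depends only on $\gamma$ and $c$.
\end{theorem}

\begin{remarks}
{\bf 1.} The error $e$ in Theorem~\ref{T:main} may depend on $v$ and $\Omega$, and the algorithm is not told its size. The term $\|e\|_2/\sqrt k$ exceeds its counterpart in \eqref{CRT} by a power of $\log N$.

{\bf 2.} Take $G=\Z_{2n+1}^d$. Then Theorem~\ref{T:main} applies to all trigonometric polynomials with frequencies in $[-n,n]^d$. The number of points is $k(d\log 2n)^{O(1)}$, and the running time is also polynomial in the dimension.

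{\bf 3.} We take two ideas from \cite{NV}. One is regularization: sort the objects at hand into logarithmically many classes of comparable size, inside which energy can be traded for cardinality. The other is an iteration invariant by which every step either makes progress or has reached the noise level. ROMP regularizes coordinates. For Theorem~\ref{T:main} we regularize frequency bands by the ratio of their $\ell_1$ and $\ell_2$ norms, and for Theorem~\ref{T:fast} by the number of subbands they contain.

{\bf 4.} The search through nested bands comes from \cite{GL,KM,AGS}, and the Update step from \cite{NT,BD}. The use of many scales, with more repetitions at some than at others, is in the spirit of \cite{GSTV}. What is new in Theorem~\ref{T:main} is a recursion. A signal that depends on $\Omega$ can make bands of tiny energy look huge on the sampled points, and so spoil the search. We show that such bands are few. They can therefore be found and subtracted by the same algorithm with a smaller sparsity level, and the costs form a geometric series.

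{\bf 5.} We do not obtain $k\log^{O(1)}N$ measurements and almost linear time with a single algorithm. The powers of the logarithm are also large: the proof of Theorem~\ref{T:main} gives $26$ for the measurements and $33$ for the time. We have not optimized them, and we make no claim about practical performance.
\end{remarks}

Section~\ref{s:main} contains the proof of Theorem~\ref{T:main}. Section~\ref{s:fast}, which can be read independently, contains the proof of Theorem~\ref{T:fast}.

\section{Proof of Theorem~\ref{T:main}}\label{s:main}

The recursion requires a more general problem, in which several functions with common frequencies are recovered together.

\begin{definition}[System]
A \emph{system} $\cX=(A,H,\Psi)$ consists of a finite set $A$, a product $H$ of nontrivial finite cyclic groups, and a finite set $\Psi$ of functions on $A$ bounded by $1$ in modulus. We require that $\Psi$ contain the Fourier basis of $\Z_{|A|}$, under some enumeration of $A$. The functions $\psi(a)\chi_b(h)$ on $A\times H$, for $\psi\in\Psi$ and $b\in H$, are the \emph{atoms}.
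\end{definition}

Let $\ip\cdot\cdot$ and $\|\cdot\|$ be the inner product and the $L_2$ norm for the uniform probability on $A\times H$. For a list $Y$ of points, $\ip\cdot\cdot_Y$ and $\|\cdot\|_Y$ are the corresponding averages over $Y$, and $r(Y)$ is the vector of values of $r$. Repeated points of a list count as different entries.

Every function on $A\times H$ has a unique expansion $r(a,h)=\sum_{b\in H}\hat r(a,b)\chi_b(h)$. We write $r|_b$ for the component with frequency $b$, and $r|_S$ for the sum of the components with $b\in S$. Different components are orthogonal. Let $\|r\|_*$ be the least $\ell_1$ norm of the coefficients in a representation of $r$ by atoms. For real $t>0$ put
$$
\|r\|_{[t]}=\max\big(\|r\|,\ \|r\|_*/\sqrt t\big).
$$
Each atom is bounded by $1$ and has a single frequency, so
\begin{equation}\label{atomic}
\|r\|\le\|r\|_*=\sum_{b\in H}\big\|r|_b\big\|_* .
\end{equation}
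Expanding in the Fourier basis of $\Z_{|A|}\times H$ and using the Cauchy--Schwarz inequality, we also have
\begin{equation}\label{sparse}
\|r\|_*\le\sqrt{s|A|}\,\|r\|\qquad\text{if $r$ has at most $s$ frequencies.}
\end{equation}

In Section~\ref{s:construction} we attach to a system and a real \emph{budget} $k>0$ a list $\Omega(\cX,k)$ of points of $A\times H$, and we specify the pursuit with sparsity level $s=\lfloor k/|A|\rfloor$. The construction draws random lists, each of which is meant to satisfy a restricted isometry condition. We call it \emph{successful} if they all do.

\begin{theorem}[Iteration invariant]\label{T:it}
Suppose that the construction of $\Omega=\Omega(\cX,k)$ is successful. Let $f$ be any function on $A\times H$, let $x=f(\Omega)+e$, and let $S\subset H$ with $|S|\le s$. Put
$$
E=\max\big(\|f-f|_S\|_{[k]},\ \|e\|_2/\sqrt k\big).
$$
If an iteration of the pursuit turns $g$ into $g^+$, then at least one of the following holds:
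\begin{enumerate}
\item[(i)] $\|f|_S-g^+\|\le\frac12\|f|_S-g\|$;
\item[(ii)] $\|f|_S-g^+\|\le3E$.
\end{enumerate}
Consequently, after $\ell$ iterations,
\begin{equation}\label{after}
\|f|_S-g\|\le\max\big(2^{-\ell}\|f\|,\ 3E\big).
\end{equation}
\end{theorem}

The \emph{initial system} has a one-point set $A$, the group $H=G$, and $\Psi=\{1\}$. Put $L=\lceil\log_2N\rceil+1$.

\begin{proposition}[Cost]\label{P:cost}
For the initial system and a budget $1\le k\le2N$, the list $\Omega$ has $O(kL^{26})$ points, and an iteration takes time $O(k^2L^{33})$. The construction takes time $kL^{O(1)}$ and is successful with probability at least $1-1/N$.
\end{proposition}

These two statements imply Theorem~\ref{T:main}. In the initial system, $\|\cdot\|$ and $\|\cdot\|_*$ are the $\ell_2$ and $\ell_1$ norms of the Fourier coefficients. Use the budget $2k$, and let $S$ be the support of $v_{2k}$. Every coordinate of $v-v_{2k}$ has modulus at most $\|v-v_k\|_1/k$, so $\|v-v_{2k}\|_2\le\|v-v_k\|_1/\sqrt k$. Hence $E\le(\|v-v_k\|_1+\|e\|_2)/\sqrt k$. Now \eqref{after} with $\ell=\lceil\log_2(1/\e)\rceil$ and the triangle inequality give \eqref{main bound}.

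\subsection{Restricted isometries and bands}

\begin{definition}[Restricted isometry condition]
A list $Y$ in $A\times H$ satisfies $\mathrm{RIC}(t,\delta)$ if for all functions $r$ and $w$,
$$
|\ip rw_Y-\ip rw|\le\delta\,\|r\|_{[t]}\|w\|_{[t]} .
$$
\end{definition}

The next proposition is the only probabilistic result that we use.

\begin{proposition}[Random lists \cite{BDJR}]\label{P:RIC}
There are absolute constants $C_1,c_1>0$ such that for $t\ge1$ and $0<\delta\le1/2$, a list of
$$
m\ge C_1\delta^{-2}\,t\,\log(2|\Psi||H|)\log^2(2t/\delta)
$$
independent uniform points satisfies $\mathrm{RIC}(t,\delta)$ with probability at least $1-2\exp(-c_1\delta^2m/t)$.
\end{proposition}

\begin{proof}
Theorem~1.1 of \cite{BDJR} states the following. Let $Z_1,\dots,Z_m$ be independent copies of a random vector $Z\in\C^p$ with $\|Z\|_\infty\le1$. Let $W$ be a subset of the $\ell_1$ ball of radius $\sqrt t$, and let $\delta_0$ be below an absolute constant. If $m\ge C\delta_0^{-2}t\log(2p)\log^2(t/\delta_0)$, then with probability at least $1-2\exp(-\delta_0^2m/t)$,
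$$
\sup_{z\in W}\Big|\frac1m\sum_{j=1}^m|\ip z{Z_j}|^2-\mathbb E|\ip zZ|^2\Big|
\le C\delta_0\Big(1+\sup_{z\in W}\mathbb E|\ip zZ|^2\Big).
$$
Let $Z$ list the conjugate values of the atoms at a uniform point. Let $W$ consist of the coefficient vectors in that $\ell_1$ ball which represent functions with $\|r\|\le1$. We get $\big|\|r\|_Y^2-\|r\|^2\big|\le2C\delta_0\|r\|_{[t]}^2$ for all $r$. Polarization gives $\mathrm{RIC}(t,4C\delta_0)$.
\end{proof}

Given a vector $z$ indexed by a list $Y$, define its \emph{observation} $u$, a function on $A\times H$, by
$$
\hat u(a,b)=\frac{|A|}{|Y|}\sum_{y=(a,h)\in Y}z(y)\,\overline{\chi_b(h)} .
$$
Thus $\ip uw=\ip zw_Y$ for all $w$. If $|A|\le|Y|$, one component of $u$ can be computed in time $O(|Y|L)$.

\begin{lemma}[Accuracy of the observation]\label{L:obs}
Let $Y$ satisfy $\mathrm{RIC}(t,\delta)$ with $\delta\le1$, and let $u$ be the observation of $r(Y)+e$. Then for every $U\subset H$ with $|U||A|\le t$,
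$$
\|(u-r)|_U\|\le\delta\|r\|_{[t]}+2\|e\|_2/\sqrt{|Y|}.
$$
\end{lemma}

\begin{proof}
Let $w=w|_U$ and $\|w\|=1$. By \eqref{sparse} we have $\|w\|_{[t]}=1$, and hence $\|w\|_Y\le2$. The claim follows from $\ip{u-r}w=\ip rw_Y-\ip rw+\ip ew_Y$.
\end{proof}

We next divide the frequencies into finer and finer bands. Let $H=\Z_{q_1}\times\dots\times\Z_{q_d}$ have order at most $N$. Consider the groups
$$
\Z_{q_1}\times\dots\times\Z_{q_{l-1}}\times\Z_Q ,
$$
where $l=1,\dots,d$ and, for each $l$, the number $Q$ runs through the powers $2,4,8,\dots$ below $q_l$ and then takes the value $q_l$. Call these groups $H_1,\dots,H_J$ in this order, and put $H_0=\{0\}$. Then $H_J=H$ and $J\le2L$.

Define $\pi_i:H_i\to H$ by reading the last coordinate as an integer in $\{0,\dots,Q-1\}$ and appending zeros. This map need not be a homomorphism. Expand
$$
\chi_b\circ\pi_i=\sum_{c\in H_i}\kappa_i(b,c)\chi_c,\qquad b\in H.
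$$
The \emph{label} $c_i(b)\in H_i$ agrees with $b$ in the first $l-1$ coordinates, and its last coordinate $c_l$ makes $c_l/Q$ nearest to $b_l/q_l$ modulo $1$. Here and below, ties are broken by a fixed rule. We put $c_0(b)=0$, and note that $c_J(b)=b$.

\begin{lemma}[Bands]\label{L:bands}
For $1\le i\le J$ and $b\in H$,
$$
\sum_c|\kappa_i(b,c)|^2=1,\qquad\sum_c|\kappa_i(b,c)|\le2L,\qquad|\kappa_i(b,c_i(b))|\ge2/\pi .
$$
Moreover, each element of $H_{i-1}$ has at most four explicit \emph{successors} in $H_i$, such that $c_i(b)$ is always a successor of $c_{i-1}(b)$.
\end{lemma}

\begin{proof}
The first identity is Parseval's. The coefficient $\kappa_i(b,c)$ vanishes unless $b$ and $c$ agree in the first $l-1$ coordinates. If they agree, let $\theta$ be the distance from $b_l/q_l$ to $c_l/Q$ modulo $1$. Then
$$
|\kappa_i(b,c)|=\Big|\frac{\sin\pi Q\theta}{Q\sin\pi\theta}\Big|\le\min\Big(1,\frac1{2Q\theta}\Big).
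$$
These bounds sum to at most $3+\ln Q\le2L$. For the label we have $\theta\le1/(2Q)$, and the quotient is at least $2/\pi$.

If stage $i$ starts a new coordinate, then $Q=2$ and there are two successors. Otherwise $Q$ is replaced by some $Q'\le2Q$. The new fraction then lies in a known interval of length $1/Q+1/Q'\le3/Q'$, which leaves at most four choices.
\end{proof}

\subsection{The measurements and the algorithm}\label{s:construction}

The following parameters are common to all levels of the recursion:
$$
\eta=\frac{c_0}{L^2},\qquad n_0=\Big\lceil L+4+\log_2\frac{L^4}{c_0}\Big\rceil,\qquad R=2Ln_0,\qquad K=2R,
$$
$$
\Lambda=C_0L^4,\qquad M=5L\sqrt{K\Lambda},\qquad\delta=\frac{\sqrt\eta}{8M}.
$$
The absolute constant $c_0>0$ is so small that $140Ln_0\eta\le10^{-4}$ for all $L\ge2$. The integer $C_0$ is a large absolute constant, chosen in Section~\ref{s:cost}.

Let a system $\cX$ and a budget $k\le2N$ be given. If $k<|A|$, then $s=0$, the list $\Omega(\cX,k)$ is empty, and $g$ always equals $0$. Otherwise put
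$$
\bar k=4L^2k,\qquad k_1=200\Lambda\bar k/\eta^2,\qquad m_1=\lceil\Lambda k_1/\delta^2\rceil .
$$
The \emph{scales} are the numbers $t=1,2,4,\dots$ up to the first one that is at least $\bar k/\eta$. There are at most $n_0$ of them. For each scale put
$$
\tau_t=\eta\sqrt{t/\bar k},\qquad s_t=\lceil46/\tau_t^2\rceil .
$$
All random points below are independent and uniform.

\begin{enumerate}
\item Draw a list $Y_0$ of $m_1$ points of $A\times H$. It is meant to satisfy $\mathrm{RIC}(k_1,\delta)$.
\item For each scale $t$, draw a list $A_t$ of $4\Lambda t$ points of $A\times H$. It is meant to satisfy $\mathrm{RIC}(t,1/2)$. Let $\Psi_t$ consist of the restrictions to $A_t$ of all atoms of $\cX$, together with a Fourier basis on $A_t$.
\item For each scale $t$ and each $1\le i\le J$, form the system $\cX_{t,i}=(A_t,H_i,\Psi_t)$. Draw a list $Y_{t,i}$ of $m_1$ points of $A_t\times H_i$. It is meant to satisfy $\mathrm{RIC}(k_1,\delta)$ in that system. Construct $\Omega(\cX_{t,i},k/K)$ recursively.
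\end{enumerate}
Consider the maps
\begin{equation}\label{map}
A_t\times H_i\to A\times H,\qquad\big((a,h),h'\big)\mapsto\big(a,\,h+\pi_i(h')\big).
\end{equation}
The list $\Omega(\cX,k)$ is the concatenation of $Y_0$ and the images under these maps of all lists $Y_{t,i}$ and $\Omega(\cX_{t,i},k/K)$. The sets $\Psi_t$ serve only in the analysis and are never computed. Since $\tau_t\le1$, we have $s_t\le47/\tau_t^2$, and therefore
\begin{equation}\label{fits}
s_t|A_t|\le k_1 .
\end{equation}

Let $r=f-g$ be the residual, and let $r^{t,i}$ be its composition with \eqref{map}. The vector $x-g(\Omega)$ contains inaccurate values of $r$ on $Y_0$, and of $r^{t,i}$ on $Y_{t,i}$ and on $\Omega(\cX_{t,i},k/K)$. We refer to them as the data.

\bigskip
\noindent\textsc{One iteration}

\nopagebreak\smallskip
\noindent\fbox{\parbox{0.96\textwidth}{
\begin{description}
\item[Identify] Let $T_0=H_0$. For $i=1,\dots,J$, call the successors of the elements of $T_{i-1}$ \emph{candidates}, and do the following for each scale $t$.
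\begin{description}
\item[Recurse] Run $L$ iterations of the pursuit for $(\cX_{t,i},k/K)$ on the data for $r^{t,i}$. Let $g'$ be the output.
\item[Score] Subtract $g'$ from the data on $Y_{t,i}$, and let $u'$ be the observation of the difference. The \emph{score} of $c\in H_i$ is $\|(g'+u')|_c\|$. Compute it for the candidates only.
\item[Select] Keep the $s_t$ candidates of highest score, or all of them if there are fewer.
\end{description}
Let $T_i$ be the set of candidates kept at some scale. At the end, put $T=T_J$.
\item[Estimate] Compute $u|_T$, where $u$ is the observation of the data on $Y_0$.
\item[Update] Let $g^+$ consist of the $s$ components of $g+u|_T$ of largest norm.
\end{description}
}}
\bigskip

\subsection{Proof of the iteration invariant}

We argue by induction on the depth of the recursion. There is nothing to prove when $s=0$. So let $s\ge1$, and assume Theorem~\ref{T:it} for all systems $\cX_{t,i}$ with budget $k/K$. Put
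$$
\rho=\max\big(\|r\|_{[k]},\ \|e\|_2/\sqrt k\big).
$$
Our main task is to show that $\|r-r|_T\|\le\rho/100$. This is trivial if $\rho=0$. The set $T$ does not change when the data are multiplied by a positive number, so for this task we may assume $\rho=1$.

Fix a stage $i$. The part of the residual in the band $c\in H_i$ is the function
$$
P_cr=\sum_{b\in H}\kappa_i(b,c)\,r|_b
$$
on $A\times H$. We measure it in three ways:
$$
\nu_c=\|P_cr\|,\qquad\mu_c=\|P_cr\|_*,\qquad\nu_{c,t}=\|P_cr\|_{A_t}.
$$
Orthogonality gives
\begin{equation}\label{nu}
\nu_c^2=\sum_b|\kappa_i(b,c)|^2\,\big\|r|_b\big\|^2 .
\end{equation}
Hence, by Lemma~\ref{L:bands} and \eqref{atomic},
\begin{equation}\label{sums}
\sum_c\nu_c^2\le1,\qquad\sum_c\mu_c\le2L\|r\|_*\le\sqrt{\bar k},\qquad\nu_c\le\mu_c .
\end{equation}
The restricted isometry condition for $A_t$, applied to each $P_cr$, gives
\begin{equation}\label{sampled}
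|\nu_{c,t}^2-\nu_c^2|\le\tfrac12\max\big(\nu_c^2,\ \mu_c^2/t\big).
\end{equation}
Finally, $r^{t,i}(y,h')=\sum_c(P_cr)(y)\chi_c(h')$ for $y\in A_t$ and $h'\in H_i$. So in the system $\cX_{t,i}$ we have
\begin{equation}\label{child}
\big\|r^{t,i}|_c\big\|=\nu_{c,t},\qquad\big\|r^{t,i}|_c\big\|_*\le\mu_c .
\end{equation}

The norm of $r^{t,i}$ can be much larger than that of $r$. The recursive call removes this excess, whether or not the responsible bands are candidates.

\begin{lemma}[Removing the large bands]\label{L:remove}
The output of the Recurse step satisfies $\|r^{t,i}-g'\|_{[k/K]}\le6M$.
\end{lemma}

\begin{proof}
Write $r'=r^{t,i}$, $k'=k/K$ and $s'=\lfloor k'/|A_t|\rfloor$, which may be zero. Let $S'$ consist of the $s'$ bands with the largest $\mu_c$, or of all bands if there are fewer. Outside $S'$ we have $\mu_c\le\sqrt{\bar k}/(s'+1)$, so
$$
\sum_{c\notin S'}\frac{\mu_c^2}t\le\frac{\bar k}{(s'+1)t}\le\frac{\bar k\,|A_t|}{k't}=16L^2K\Lambda .
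$$
By \eqref{sums}, \eqref{sampled} and \eqref{child},
$$
\|r'-r'|_{S'}\|^2\le\tfrac32\big(1+16L^2K\Lambda\big)\le M^2 .
$$
Also $\|r'-r'|_{S'}\|_*/\sqrt{k'}\le2L\sqrt K\le M$ and $\|e\|_2/\sqrt{k'}\le\sqrt K\le M$. Thus the quantity $E$ for the recursive call and the set $S'$ is at most $M$.

Since $k\le2^L$, we have $2^{-L}\|r'\|\le2^{-L}\sqrt{\bar k}\le M$. The induction hypothesis \eqref{after} now yields $\|r'|_{S'}-g'\|\le3M$. This difference has at most $2s'$ frequencies, so \eqref{sparse} gives $\|r'|_{S'}-g'\|_{[k']}\le3\sqrt2M$. Adding $\|r'-r'|_{S'}\|_{[k']}\le M$ completes the proof.
\end{proof}

Denote the score of $c$ at scale $t$ by $\tilde\nu_{c,t}$.

\begin{lemma}[Accuracy of the scores]\label{L:scores}
For every $U\subset H_i$ with $|U|\le s_t$,
$$
\sum_{c\in U}(\tilde\nu_{c,t}-\nu_{c,t})^2\le\eta .
$$
\end{lemma}

\begin{proof}
By \eqref{fits}, Lemma~\ref{L:obs} applies to $Y_{t,i}$, the function $r^{t,i}-g'$ and the set $U$. Since $k_1\ge k/K$ and $m_1\ge k/\delta^2$, Lemma~\ref{L:remove} gives
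$$
\|(g'+u'-r^{t,i})|_U\|\le6M\delta+2\delta\le\sqrt\eta .
$$
Now use \eqref{child} and the triangle inequality in each component.
\end{proof}

No single scale sees all bands. Cancellation can hide a band at a small scale, while a large scale keeps only a few bands. Regularization assigns to each band a scale at which it is visible and has few competitors.

\begin{lemma}[Regularizing the bands]\label{L:reg}
The candidates that do not belong to $T_i$ satisfy $\sum\nu_c^2\le28n_0\eta$.
\end{lemma}

\begin{proof}
We ignore bands with $\nu_c=0$. For each scale $t$ let
$$
I_t=\big\{c:\ t/2<(\mu_c/\nu_c)^2\le t\big\}.
$$
A band in none of these classes has $\nu_c^2\le\eta\mu_c^2/\bar k$. By \eqref{sums}, all such bands together contribute at most $\eta$.

Fix $t$ and write $\tau=\tau_t$. By \eqref{sums}, $\sum_{c\in I_t}\nu_c\le\sqrt{2\bar k/t}$. So the bands of $I_t$ with $\nu_c\le\tau$ contribute at most $\tau\sqrt{2\bar k/t}\le2\eta$.

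We claim that every candidate whose score exceeds $\tau/2$ is kept. Such a band has $\nu_{c,t}>\tau/4$ or $|\tilde\nu_{c,t}-\nu_{c,t}|>\tau/4$. In the first case, \eqref{sampled} gives $\max(\nu_c,\mu_c/\sqrt t)>\tau/5$. By \eqref{sums}, the number of these bands is at most
$$
\frac{25}{\tau^2}+\frac5\tau\sqrt{\frac{\bar k}t}=\frac{25+5\eta}{\tau^2}\le\frac{30}{\tau^2}.
$$
The second case occurs for fewer than $16/\tau^2$ bands, because $\lceil16/\tau^2\rceil$ of them would violate Lemma~\ref{L:scores}. So at most $s_t$ scores exceed $\tau/2$, which proves the claim.

Let $U$ be the set of discarded candidates $c\in I_t$ with $\nu_c>\tau$. Then $|U|\le1/\tau^2\le s_t$. For $c\in U$, the claim gives $\tilde\nu_{c,t}\le\nu_c/2$. On the other hand $\mu_c^2/t\le\nu_c^2$, so \eqref{sampled} gives $\nu_{c,t}\ge\nu_c/\sqrt2$. The error of the score is therefore at least $\nu_c/5$, and Lemma~\ref{L:scores} shows that $\sum_{c\in U}\nu_c^2\le25\eta$.

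Summing over the scales, we obtain at most $\eta+27n_0\eta$.
\end{proof}

\begin{lemma}[Capturing the energy]\label{L:energy}
We have $\|r-r|_T\|\le\rho/100$.
\end{lemma}

\begin{proof}
For $b\notin T$, consider the first stage $i$ at which $c_i(b)\notin T_i$. By Lemma~\ref{L:bands}, the label $c_i(b)$ is a discarded candidate, and $|\kappa_i(b,c_i(b))|\ge2/\pi$. By \eqref{nu} and Lemma~\ref{L:reg}, the frequencies lost at stage $i$ satisfy
$$
\sum\big\|r|_b\big\|^2\le\frac{\pi^2}4\cdot28n_0\eta\le70n_0\eta .
$$
There are at most $2L$ stages, and $140Ln_0\eta\le10^{-4}$.
\end{proof}

We can now complete the induction, and we drop the normalization $\rho=1$. Let $w=g+u|_T$, so that $w-f=(u-r)|_T-(r-r|_T)$. By Lemma~\ref{L:obs} for $Y_0$ and by Lemma~\ref{L:energy}, every set $U$ of at most $2s$ frequencies satisfies
$$
\|(w-f)|_U\|\le3\delta\rho+\rho/100\le\rho/50 .
$$
Let $U$ be the union of $S$ and the frequencies of $g^+$. Among the functions with at most $s$ frequencies, $g^+$ is a closest one to $w|_U$. Hence
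$$
\|f|_S-g^+\|\le2\,\|f|_S-w|_U\|\le\rho/25+2E .
$$
Put $z=f|_S-g$. This function has at most $2s$ frequencies, so $\rho\le\sqrt2\|z\|+E$ by \eqref{sparse}. Therefore
$$
\|f|_S-g^+\|\le0.06\|z\|+2.04E .
$$
If $\|z\|\ge5E$, this gives (i). Otherwise it gives (ii). Theorem~\ref{T:it} is proved. \qed

\subsection{Proof of Proposition~\ref{P:cost}}\label{s:cost}

Each system has at most $R$ subsystems $\cX_{t,i}$, and their budgets are smaller by the factor $K=2R$. So the recursion has depth $O(L)$. It contains at most $2k$ systems with a nonempty list, and it draws $O(kR)$ random lists in all.

Every group that occurs has order at most $N$, and $|\Psi_t|\le N|\Psi|+|A_t|$. Thus $\log(2|\Psi||H|)=O(L^2+\log C_0)$ in every system. For all parameters $(t,\delta')$ of the required isometry conditions, $\log(2t/\delta')=O(L+\log C_0)$, and the corresponding list has at least $\Lambda t/\delta'^2$ points. So Proposition~\ref{P:RIC} applies when $C_0$ is large. Conditionally on the lists that define its system, each list fails with probability at most $2\exp(-c_1C_0L^4)$. For large $C_0$, the union bound gives total failure probability at most $1/N$.

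With $C_0$ fixed, we have $R=O(L^2)$, $\delta^{-2}=O(L^{10})$, $k_1=O(kL^{10})$ and $m_1=O(kL^{24})$. Let $m(k)$ be the largest length of a list with budget $k$. It vanishes for $k<1$, and
$$
m(k)\le(R+1)m_1+R\,m(k/K).
$$
Since $R/K=1/2$, we get $m(k)=O(kL^{26})$. With each point we store its position in each of the $O(L)$ systems through which it was mapped. The construction then takes time $kL^{O(1)}$.

Within an iteration, computing $g(\Omega)$ takes time $O(m(k)kL)$. Each stage has at most $4\sum_ts_t=O(kL^6)$ candidates. The scores and the final estimate therefore take time
$$
O(R\cdot kL^6\cdot m_1L)=O(k^2L^{33}),
$$
and this also covers the selections. So the time $T(k)$ of an iteration satisfies
$$
T(k)\le O(k^2L^{33})+RL\cdot T(k/K).
$$
Since $RL/K^2\le1/2$, we conclude that $T(k)=O(k^2L^{33})$. \qed

\section{Almost linear time: proof of Theorem~\ref{T:fast}}\label{s:fast}

The parameters of Section~\ref{s:main} are not used here. We regard the frequencies as the points $\xi\in\{0,1/N,\dots,(N-1)/N\}$, so that $f(h)=\sum_\xi v(\xi)\ex(h\xi)$, where $\ex(\theta)=\exp(2\pi i\theta)$. Let $\tn\theta$ be the distance from $\theta$ to the nearest integer. Fix an integer $D\ge1$ with $(1+5/D)^2\le1+\gamma$, and put
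$$
n=\lceil\log_2N\rceil+2,\qquad R=\lceil(c+3)n\rceil,\qquad\zeta=N4^{-R}\le N^{-c}/2000 .
$$
The sign $\lesssim$ hides a factor $Cn^C$, where $C$ depends only on $D$ and $c$.

\begin{theorem}[Iteration invariant in $\ell_1$]\label{T:it2}
There are a list $\Omega$, depending only on $N,k,D,c$, and a procedure that takes $\Phi v$ and any $k$-sparse $g$ to a $k$-sparse $g^+$ with
$$
\|v-g^+\|_1\le\tfrac1{20}\|v-g\|_1+3\|v-v_k\|_1+24\zeta\|v\|_1 .
$$
Both the list and $g^+$ are computed deterministically in time $\lesssim k^{1+\gamma}$.
\end{theorem}

After $R$ iterations from $g=0$, the error is at most $4\|v-v_k\|_1+27\zeta\|v\|_1$. So Theorem~\ref{T:it2} implies Theorem~\ref{T:fast}.

Hashing with primes, as in \cite{I10}, needs about $k$ primes of size about $k$ to separate $k$ frequencies. We shall instead use one prime of size about $k^{1/D}$ at $D$ levels of the dyadic tree. The right levels depend on the signal, so the measurements include all choices. This is an analogue of reusing a seed on a block source \cite{NZ} and of trying all places to cut a source \cite{NTS}. The filters, and the subtraction of $g$ on the frequency side, follow \cite{HIKP}.

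\subsection{Separating the frequencies}

\begin{lemma}[Primes]\label{L:primes}
Let $0\le j\le n$, and let $\xi,\eta$ be real numbers with $|\xi-\eta|\le1/2$. Suppose that $I=\lfloor2^j\xi\rfloor-\lfloor2^j\eta\rfloor$ satisfies $|I|\ge3$. Call a prime \emph{bad for $I$} if it divides one of $I-2,\dots,I+2$. There are at most $5n$ bad primes, and every other prime $p$ satisfies
$$
\max\Big(\tn{\xi-\eta},\ \tn{\lfloor2^j/p\rfloor(\xi-\eta)}\Big)\ge1/p .
$$
\end{lemma}

\begin{proof}
The five integers are nonzero and at most $2^n$ in modulus, so each has at most $n$ prime factors. Put $\theta=\xi-\eta$ and $\sigma=\lfloor2^j/p\rfloor$. Suppose that $|\theta|<1/p$ and that $|\sigma\theta-a|<1/p$ for an integer $a$. Each of the differences $I-2^j\theta$, $\,2^j\theta-p\sigma\theta$ and $p\sigma\theta-pa$ is then less than $1$ in modulus. So $|I-pa|<3$, and $p$ is bad.
\end{proof}

Fix an \emph{order} $K$ with $2k\le K\le2N$, and put $B=\lceil K^{1/D}\rceil\ge2$. A \emph{pattern} consists of a prime $p$ among the first $10DBn$ primes, and of levels $j_1,\dots,j_D\in\{0,\dots,n\}$. Its \emph{multipliers} are
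$$
1,\ \lfloor2^{j_1}/p\rfloor,\ \dots,\ \lfloor2^{j_D}/p\rfloor .
$$
The pattern \emph{separates} a set if for any two distinct elements $\xi,\eta$ of the set, some multiplier $\sigma$ satisfies $\tn{\sigma(\xi-\eta)}\ge1/p$.

\begin{lemma}[Regularizing the support]\label{L:tree}
Every set of at most $K$ frequencies can be partitioned into at most
$$
P=\lceil24B(12n)^D\ln(2K)\rceil\lesssim B
$$
pieces, each separated by some pattern. The pieces and their patterns can be found in time $\lesssim KB^3$.
\end{lemma}

\begin{proof}
It suffices to find, in any nonempty set $S$ with $|S|\le K$ and in time $\lesssim KB^2$, a separated subset of size at least $|S|/(24B(12n)^D)$. Removing such a subset $P$ times leaves nothing.

The dyadic intervals $[a2^{-j},(a+1)2^{-j})$ in $[0,1)$ form a binary tree. We call $j$ the level and $a$ the index of the interval. An interval of level $n$ contains at most one frequency.

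Let $W$ be a family of at least $6B$ intervals of a common level. We claim that at some smaller level there are at least $|W|/(12Bn)$ intervals, each containing at least $3B$ members of $W$. To see this, move up the tree one level at a time. Whenever an interval contains at least $3B$ unused members of $W$, mark it and declare these members used. Each of its two children has passed on fewer than $3B$ unused members, so a marked interval uses fewer than $6B$. Fewer than $3B$ members remain unused at the end. Hence at least $|W|/(12B)$ intervals are marked. They lie on at most $n$ levels, and the claim follows.

One half of $[0,1)$ contains at least half of $S$. Let $W_1$ be the family of intervals of level $j_1=n$ in that half which meet $S$. Apply the claim as long as possible. This produces families $W_1,\dots,W_{\ell+1}$ at levels $j_1>\dots>j_{\ell+1}$, with $1\le|W_{\ell+1}|<6B$. Consequently
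$$
|S|\le12B(12Bn)^\ell .
$$
Choose one interval of $W_{\ell+1}$. For $i=\ell,\dots,1$, inside each chosen interval of $W_{i+1}$ choose $B$ intervals of $W_i$ whose indices are congruent modulo $3$, and call them siblings. The chosen intervals of $W_1$ determine a set $S'\subset S$ of size $B^\ell\ge|S|/(12B(12n)^\ell)$. Since $B^\ell\le K\le B^D$, we have $\ell\le D$.

Say that a prime \emph{spoils} $\xi\in S'$ if it is bad for the difference between the index of a chosen interval containing $\xi$ and the index of one of its siblings. At most $5DBn$ primes spoil a given $\xi$. So one of the first $10DBn$ primes, say $p$, spoils at most half of $S'$.

Two distinct unspoiled frequencies lie in distinct siblings at some level $j_i$ with $i\le\ell$, and they differ by less than $1/2$. By Lemma~\ref{L:primes}, the unspoiled frequencies are separated by the pattern with prime $p$ and levels $j_1,\dots,j_\ell$, padded with zeros.

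The families $W_i$ are found in time $\lesssim K$, by visiting only intervals that meet $S$. Testing all primes on all pairs of siblings takes time $\lesssim KB^2$.
\end{proof}

Frequencies outside a piece can still interfere with it. A second prime makes this rare. A \emph{hash} is a pattern together with a prime $q$ among the first $5000nP$ primes. It has $D+3$ coordinates $(\sigma_i,p_i)$: the multipliers of the pattern, each paired with $p$, and the multipliers $1$ and $\lfloor2^n/q\rfloor$, each paired with $q$. We say that $\eta$ is \emph{near} $\xi$ under the hash if
$$
\tn{\sigma_i(\eta-\xi)}<\frac1{2p_i}\qquad\text{for all }i .
$$
There are $\lesssim B^2$ hashes, and $p_i\lesssim B$ by Chebyshev's bound for primes.

\begin{lemma}[Interference]\label{L:inter}
Let $S'$ be separated by a pattern, and let $r\in\C^N$. Averaging over the hashes with this pattern, we have
$$
\operatorname*{Ave}_q\ \sum_{\xi\in S'}\ \sum_{\substack{\eta\ne\xi\\ \eta\text{ near }\xi}}|r(\eta)|\le\frac{\|r\|_1}{1000P}.
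$$
\end{lemma}

\begin{proof}
Fix $\eta$. By separation, at most one $\xi\in S'$ satisfies the first $D+1$ conditions of nearness, and these do not involve $q$. Suppose that there is one and that $\xi\ne\eta$. Shift $\eta$ by an integer so that $1/N\le|\xi-\eta|\le1/2$. Since $2^n\ge4N$, Lemma~\ref{L:primes} applies with $j=n$. It shows that the last two conditions hold for at most $5n$ of the $5000nP$ primes $q$.
\end{proof}

\subsection{The measurements}

For a prime $p$ consider the filter
$$
w_p(\theta)=\Big(\frac{\sin4\pi p\theta}{4p\sin\pi\theta}\Big)^{2R}.
$$
It is a trigonometric polynomial of degree less than $4pR$. It satisfies $0\le w_p\le w_p(0)=1$, and $w_p(\theta)\le4^{-R}$ when $\tn\theta\ge1/(4p)$. Let $Q_p$ be the least power of two that is at least $32(D+3)pR$. Bernstein's inequality gives $|w_p'|\le8\pi pR$, so
$$
w_p(\theta)\ge1-\frac1{2(D+3)}\qquad\text{when }\tn\theta\le\frac1{2Q_p}.
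$$

Fix a hash. Its \emph{buckets} are the points $\beta\in[0,1)^{D+3}$ with $Q_{p_i}\beta_i\in\Z$ for all $i$. The weight of a frequency $\eta$ in the bucket $\beta$ is
$$
W_\beta(\eta)=\prod_iw_{p_i}(\sigma_i\eta-\beta_i).
$$
The \emph{home} of $\xi$ is the bucket nearest to $(\sigma_i\xi)_i$ modulo $1$. In its home, $\xi$ has weight at least $1/2$, and every frequency that is not near $\xi$ has weight at most $4^{-R}$.

For the shifts $a=0,1,2,4,\dots,2^n$, expanding the filters gives
\begin{equation}\label{buckets}
\sum_\eta v(\eta)W_\beta(\eta)\,\ex(a\eta)
=\sum_{\substack{h\in\Z^{D+3}\\|h_i|<4p_iR}}\Big(\prod_i\widehat{w}_{p_i}(h_i)\Big)\,\ex(-h\cdot\beta)\,f\Big(a+\sum_ih_i\sigma_i\Big).
\end{equation}
Let $\Omega_K$ list the arguments of $f$ on the right side, over all hashes and shifts. For each hash and shift, there are $\lesssim B^{D+3}$ arguments and buckets, and one fast Fourier transform evaluates \eqref{buckets} in all buckets. Since $B^D\lesssim K$, the length of $\Omega_K$, the total number of buckets and the total time are all
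\begin{equation}\label{size}
\lesssim B^{D+5}\lesssim K^{1+5/D}.
\end{equation}

Let $g$ be $k$-sparse, and put $r=v-g$. We subtract from \eqref{buckets} the contribution of each frequency $\eta$ of $g$, but only in the buckets with $\tn{\sigma_i\eta-\beta_i}<1/(4p_i)$ for all $i$. There are $\lesssim1$ such buckets for each frequency and hash, so the time stays within \eqref{size}. The terms omitted from any one bucket total at most $4^{-R}\|g\|_1$.

Denote the resulting values by $Z_\beta(a)$. If $\beta$ is the home of $\xi$, then for every shift $a$,
\begin{equation}\label{home}
\big|Z_\beta(a)-W_\beta(\xi)\,r(\xi)\,\ex(a\xi)\big|\le\lambda(\xi),
\end{equation}
where
$$
\lambda(\xi)=\sum_{\substack{\eta\ne\xi\\ \eta\text{ near }\xi}}|r(\eta)|+4^{-R}\big(\|r\|_1+\|g\|_1\big).
$$
Given a set $S$ of at most $K$ frequencies, partition it by Lemma~\ref{L:tree}. For $\xi\in S$, let $\bar\lambda(\xi)$ be the average of $\lambda(\xi)$ over the hashes whose pattern is that of the piece containing $\xi$. Lemma~\ref{L:inter}, together with $|S|\le N$ and $\|g\|_1\le\|r\|_1+\|v\|_1$, gives
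\begin{equation}\label{total}
\sum_{\xi\in S}\bar\lambda(\xi)\le\Delta:=\frac{\|r\|_1}{500}+\zeta\|v\|_1 .
\end{equation}

\subsection{Proof of Theorem~\ref{T:it2}}

We specify and analyze the three steps of the pursuit in turn.

\smallskip
{\bf Identify.} Use the order $K_1=2k$. Each bucket with nonzero values proposes one frequency, as follows. Let $\phi_j$ be the argument of $Z_\beta(2^j)/Z_\beta(0)$, divided by $2\pi$. Put $\theta_0=\phi_0$. For $j=1,\dots,n$, let $\theta_j$ be the number nearest to $\theta_{j-1}$ with $2^j\theta_j\equiv\phi_j\pmod1$. The bucket proposes the frequency nearest to $\theta_n$ modulo $1$. Let $T$ be the set of all proposals.

Suppose that $|r(\xi)|>10\lambda(\xi)$ under some hash. In the home of $\xi$, the relative error in \eqref{home} is then at most $1/5$. Hence
$$
\tn{\phi_j-2^j\xi}\le\frac1\pi\arcsin\frac15<\frac18\qquad\text{for all }j .
$$
It follows by induction that $\tn{\theta_j-\xi}<2^{-j}/8$. Indeed, the admissible values of $\theta_j$ are $2^{-j}$ apart. Modulo $1$, one of them is within $2^{-j}/8$ of $\xi$, and hence within $3\cdot2^{-j}/8$ of $\theta_{j-1}$, so it is the one chosen. Since $2^n\ge4N$, the home of $\xi$ proposes $\xi$.

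Thus every $\xi\notin T$ satisfies $|r(\xi)|\le10\lambda(\xi)$ under every hash. By \eqref{total},
\begin{equation}\label{missed}
\big\|r|_{U\setminus T}\big\|_1\le10\Delta\qquad\text{whenever }|U|\le2k .
\end{equation}

\smallskip
{\bf Estimate.} Let $b$ be the total number of buckets for the order $K_1$, and use the order $K_2=\min(2N,\max(2k,b))$. This number does not depend on the signal, and $|T|\le K_2\lesssim k^{1+5/D}$. The set $T$ is known, so the algorithm can compute its partition from Lemma~\ref{L:tree}.

For $\xi\in T$, let $u(\xi)$ be the average of $Z_\beta(0)/W_\beta(\xi)$ over the hashes whose pattern is that of the piece containing $\xi$. Here $\beta$ is the home of $\xi$ under each hash. Put $u=0$ outside $T$. By \eqref{home} and \eqref{total},
\begin{equation}\label{estimated}
\big\|u-r|_T\big\|_1\le2\Delta .
\end{equation}

\smallskip
{\bf Update.} Let $w=g+u$ and $g^+=w_k$. Let $U$ be the union of the supports of $g^+$ and $v_k$. Since $w-v=u-r$, the estimates \eqref{missed} and \eqref{estimated} give $\|(w-v)|_U\|_1\le12\Delta$. The vector $g^+$ is a best $k$-sparse approximation of $w|_U$, so
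$$
\|v_k-g^+\|_1\le2\,\big\|v_k-w|_U\big\|_1\le24\Delta+2\|v-v_k\|_1 .
$$
Adding $\|v-v_k\|_1$ and using $24/500<1/20$, we obtain the inequality of Theorem~\ref{T:it2}.

The list $\Omega$ is the concatenation of $\Omega_{K_1}$ and $\Omega_{K_2}$. By Lemma~\ref{L:tree} and \eqref{size}, its length and the running time are
$$
\lesssim K_2^{1+5/D}\lesssim k^{(1+5/D)^2}\le k^{1+\gamma}.
$$
This proves Theorem~\ref{T:it2}, and with it Theorem~\ref{T:fast}. \qed

\end{document}
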